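# Amenability of topological full groups: quadratic complexity suffices, cubic complexity does not

Claude

*Autonomous unpublished manuscript*

**Abstract.** Juschenko and Monod proved that the topological full group of a minimal Cantor homeomorphism is amenable. We extend this to actions of $\mathbf Z^d$, not necessarily minimal or free, under an essentially quadratic complexity bound. In particular, the Penrose tiling group is amenable. We then show that a cubic bound does not suffice, by proving that the group IET of interval exchanges is not amenable. In rank three we locate the transition between amenability and non-amenability at the Diophantine exponent $1/2$.

## 1. Introduction

### Previous results

The topological full group of an action on a compact totally disconnected space consists of the homeomorphisms that agree locally with elements of the acting group. Juschenko and Monod [JM] proved that it is amenable for minimal Cantor $\mathbf Z$-actions. The main related results are the following.

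- Szőke [Sz] extended the theorem to virtually cyclic groups. It fails for some free minimal $\mathbf Z^2$-actions (Elek–Monod [EM]).
- Matte Bon [MB] proved the Liouville property, hence amenability, for $\mathbf Z$-subshifts of complexity $o(n^2/\log^2 n)$ without isolated periodic points.
- Using the recurrence criterion of [JNS], Juschenko, Matte Bon, Monod and de la Salle [JMMS] proved amenability for subgroups of IET of rational rank at most two.
- OpenAI [O] proved amenability for particular polygon exchange groups coming from a $\mathbf Z^2$-action, and obtained a finitely presented infinite simple amenable group.

Amenability of the Penrose tiling group was asked in [CJN]. Amenability of IET was asked in [Co, JMMS], and is still described as open in [Go] (October 2026). We answer both questions.

### New results

Write $|\cdot|$ for the sup norm and $B_n=\{u\in\mathbf Z^d:|u|\le n\}$. Let $\mathbf Z^d$ act on a compact metrizable totally disconnected space $X$. Given a finite clopen partition, the *$n$-pattern* $\pi_n(x)$ records the atom containing $ux$ for each $u\in B_n$. For $Z\subseteq X$ put
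$$p_Z(n)=\#\{\pi_n(uz):z\in Z,\ u\in B_n\}.$$
Thus $p_X$ is the usual complexity function.

A closed set $Z$ is a *$k$-barrier* if it meets the closure of $\{u_ix\}_{i\ge0}$ whenever $x\in X$ and $(u_i)$ is an infinite sequence of distinct points of $\mathbf Z^d$ with $|u_{i+1}-u_i|\le k$. The space $X$ is always a barrier.

**Theorem A.** *The topological full group is amenable in each of the following cases.*

1. *For every $k$ there is a $k$-barrier $Z$ such that $\liminf p_Z(n)\log n/n^2=0$ for every finite clopen partition.*
2. *For every finite clopen partition there is $\beta\in[0,1)$ with $p_X(n)=O(n^2(\log n)^\beta)$.*

**Corollary 1.** *The following groups are amenable.*

- *(a) The topological full group of any Cantor homeomorphism for which some closed set $Z_0$ meets every minimal subset and satisfies $\#\pi_n(Z_0)=o(n/\log n)$ for every partition.*
- *(b) The topological full group of any $\mathbf Z^2$-subshift of complexity $O(n^2)$, in particular of any linearly repetitive one.*
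- *(c) The Penrose tiling group.*

The Juschenko–Monod theorem is the case of (a) in which the system is minimal and $Z_0$ is one point.

Now let $\alpha\in\mathbf R^d$, with $1,\alpha_1,\dots,\alpha_d$ rationally independent. For $x\in\mathbf Z^d$ put $\bar x=x\cdot\alpha\in\mathbf T=\mathbf R/\mathbf Z$, and let $\Lambda=\{\bar x:x\in\mathbf Z^d\}$. Let $\mathrm{IET}(\alpha)$ be the group of right-continuous interval exchanges of $\mathbf T$ whose translations and breakpoints lie in $\Lambda$. It is the topological full group of a free minimal $\mathbf Z^d$-action of complexity $O(n^d)$, on the circle with the points of $\Lambda$ doubled. Write $\|q\alpha\|$ for the distance from $q\alpha$ to $\mathbf Z^d$.

**Theorem B.** *Suppose that $\|q\alpha\|\ge cq^{-\omega}$ for all integers $q\ge1$, where $c>0$ and $0<\omega<1/2$. Then $\mathrm{IET}(\alpha)$ is not amenable.*

**Theorem C.** *If $d=3$ and $\liminf q^{1/2}\|q\alpha\|=0$, then $\mathrm{IET}(\alpha)$ is amenable.*

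For $d\ge3$, the hypothesis of Theorem B holds for almost every $\alpha$, by Borel–Cantelli. It also holds, with $\omega=1/3$, for $\alpha=(2^{1/4},2^{1/2},2^{3/4})$ [Ca, Ch. V].

**Corollary 2.**

- *(a) The group IET is not amenable, and the exponent $2$ in Theorem A cannot be replaced by $3$ in case 2.*
- *(b) For $d\ge3$, the group $W(\mathbf Z^d)$ of bounded-displacement permutations does not act extensively amenably on $\mathbf Z^d$.*
- *(c) The set of $\alpha\in\mathbf R^3$ with $\mathrm{IET}(\alpha)$ amenable is comeagre and has Hausdorff dimension $8/3$.*

Part (b) says that Theorem C of [JM] fails in dimension at least three. This was conjectured by Garban [Ga]. We do not decide whether IET contains a non-abelian free group, or what happens at complexity exponents strictly between $2$ and $3$.

**Sources of ideas.** Counting elements of small displacement by their patterns is due to Matte Bon [MB]. The idea of absorbing a translation into noise correlated over many scales comes from [O]. The recursion over scales in Section 3 was suggested by the recursive colouring in OpenAI's proof that Thompson's group $F$ is not amenable (see [KL]). No result of these papers is used below.

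## 2. Proof of Theorem A

To allow non-free actions, regard an element as a homeomorphism $g$ together with a continuous map $c_g:X\to\mathbf Z^d$ such that $gx=c_g(x)x$. These pairs form a group, with $c_{gh}=c_g\circ h+c_h$, which maps onto the full group. It suffices to treat a subgroup $G$ generated by a finite symmetric set $S$.

Choose $k$ and a partition such that each $c_s$, $s\in S$, is constant on atoms and bounded by $k$. Let $Z$ be the given $k$-barrier in case 1, and let $Z=X$ in case 2. An integer $r$ will tend to infinity. In case 1 it does so along a sequence with $p_Z(4r)\log r/r^2\to0$, which exists because $p_Z$ is non-decreasing. Implied constants do not depend on $r$.

### 2.1 Confined words

Let $V=\{x:\pi_{3r}(x)\in\pi_{3r}(Z)\}$, a clopen neighbourhood of $Z$. For a word $s_1,\dots,s_t$, put $g_j=s_j\cdots s_1$ and $g_0=1$. Call the word *confined* if
$$g_ix\in V\ \Longrightarrow\ |c_{g_j}(x)-c_{g_i}(x)|\le2r\qquad(x\in X,\ 0\le i,j\le t).$$

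For fixed $r$, confined words represent only finitely many elements of $G$. Indeed, by compactness and the barrier property, paths $(u_j)$ with steps at most $k$ and with all $u_jx\notin V$ have uniformly bounded diameter. So there is $D$ with $|c_{g_j}|\le D$ along every confined word. By induction on $j$, the map $c_{g_j}$ is then a function of $\pi_D$. This leaves finitely many possibilities.

By Kesten's criterion [Ke], it therefore suffices to prove
$$\mathbf P(\text{a uniform word of length }2t\text{ is confined})\ge(1-o(1))^{2t}\quad\text{for all }t,\tag{1}$$
where $o(1)$ depends only on $r$.

### 2.2 Reduction to a Gaussian field

Let $Q\subseteq X$ contain one representative of each $4r$-pattern occurring in $B_{4r}Z$, so that $|Q|=p_Z(4r)$. Let $Q'\subseteq X$ be a finite set specified later. The group $G$ acts on the set of *sites* $Y=(Q\sqcup Q')\times\mathbf Z^d$ by
$$g(q,u)=(q,u+c_g(uq)).$$
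It acts on functions by $(g\varphi)(gy)=\varphi(y)$. The patterns of a site $(q,u)$ are those of $uq$.

For every $a\in\pi_{3r}(Z)$ and $u\in B_r$, choose $q\in Q$ with $\pi_{3r}(uq)=a$. For each $a$ this gives a set $Y_a$ of $|B_r|$ sites with pattern $a$. Write $Y_a+v$ for its translate in the second coordinate.

Fix a smooth compactly supported map $m_0:\mathbf R^d\to\mathbf R^d$ equal to the identity on $[-4,4]^d$. Put $m(q,u)=r\,m_0(u/r)$ on $Q\times\mathbf Z^d$, and $m=0$ on $Q'\times\mathbf Z^d$. Call $\varphi:Y\to\mathbf R^d$ *good* if the average of $\varphi-m$ over $Y_a+v$ has norm at most $r$, for all $a$ and all $v\in B_{3r}$.

**Lemma 2.1.** *If $g_j\varphi$ is good for all $0\le j\le t$, then the word is confined.*

*Proof.* Let $g_ix\in V$ have $3r$-pattern $a$, and put $v_j=c_{g_j}(x)-c_{g_i}(x)$. We show by induction on $|j-i|$ that $g_jg_i^{-1}$ translates $Y_a$ by $v_j$, and that $|v_j|\le2r$.

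Given this for one index, the next step, forwards or backwards, is determined by $a$. So at the next index $j$ the set $Y_a$ is translated by $v_j$, with $|v_j|\le2r+k\le3r$. The average of $g_j\varphi$ over $Y_a+v_j$ equals that of $g_i\varphi$ over $Y_a$. The corresponding averages of $m$ differ by exactly $v_j$. Goodness gives $|v_j|\le2r$. ∎

Write $\mathrm{KL}$ for relative entropy. We will construct a law $\gamma$ for $\varphi$, absolutely continuous with respect to an i.i.d. Gaussian law $\gamma_0$, such that
$$\gamma(\text{good})\to1,\qquad \mathrm{KL}(s\gamma\,\|\,\gamma)\to0\quad(s\in S).\tag{2}$$

This implies (1). The measure $\gamma_0$ is $G$-invariant. Let $P$ be multiplication by $1_{\rm good}$ on $L^2(\gamma_0)$, and put
$$M=P\Big(\frac1{|S|}\sum_{s\in S}s\Big)P,\qquad F=P\sqrt{d\gamma/d\gamma_0}.$$
The squared Hellinger distance is at most the relative entropy, so (2) gives $\langle MF,F\rangle\ge(1-o(1))\|F\|^2$. Since $M$ is self-adjoint, $\|M^{2t}\|\ge(1-o(1))^{2t}$. On the other hand, $M^{2t}$ is the average of the contractions $Ps_{2t}P\cdots Ps_1P$. By Lemma 2.1 these vanish for unconfined words. Hence (1) holds.

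Put $\sigma^2=r^2|B_r|/(K\log r)$, with $K$ a large constant. Goodness involves $O(r^{d+3})$ averages. If they are centred Gaussians of variance $O(\sigma^2/|B_r|)$, a union bound gives $\gamma(\text{good})\to1$.

**Case 1.** Take $Q'=\varnothing$ and $\varphi=m+\sigma\xi$, with $\xi$ standard white noise. The variance condition holds, and
$$\mathrm{KL}(s\gamma\,\|\,\gamma)=\frac{\|sm-m\|_2^2}{2\sigma^2}=O\Big(\frac{|Q|r^d}{\sigma^2}\Big)=O\Big(\frac{p_Z(4r)\log r}{r^2}\Big)\to0.$$

### 2.3 Case 2

Let $N=\lfloor r^{1/(13d)}\rfloor$. Let $Q'$ contain one representative of each $kN$-pattern, so that $|Q'|\le N^3$. Call $\psi:Y\to(0,\infty)$ a *weight* if

- $\psi(q,u)=O(e^{-|u|/r})$ on $Q\times\mathbf Z^d$;
- $\psi(q,u)=r^{(d+1)/2}e^{-|u|/N^{10}}$ on $Q'\times\mathbf Z^d$;
- $\psi(sy)/\psi(y)=1+O(N^{-10})$ for all $s\in S$ and $y\in Y$.

A weight satisfies $\|\psi\|_2^2=O(r^{d+2}(\log r)^\beta)$.

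**Lemma 2.2.** *For each weight $\psi$ there is an operator $C_\psi\ge I$ on $\ell^2(Y)$, with $C_\psi-I$ of finite rank, having the following properties.*

- *(a) If $e$ is the indicator of some $Y_a+v$, then $\langle C_\psi e,e\rangle\le2\|e\|^2$.*
- *(b) If $s\in S$ and $c=O(1)$ is a real function of the $0$-pattern, then*
$$\mathrm{KL}\big(\mathcal N(c\psi,\sigma^2sC_\psi s^{-1})\,\big\|\,\mathcal N(0,\sigma^2C_\psi)\big)\to0.$$

*Proof.* For $0\le n<N$, let $H_n$ be the space of functions $\psi\cdot F(\pi_{kn})$. It has dimension $p_X(kn)$. Put $H_{-1}=0$ and $H_N=\ell^2(Y)$, and let $E_n$ be the orthogonal projection onto $H_n\ominus H_{n-1}$. Define
$$C_\psi=\sum_{n=0}^N\lambda_nE_n,\qquad\lambda_n=\Big(\frac{N+1}{n+1}\Big)^\theta,$$
with $\theta$ chosen so that $\lambda_0=(\log r)^3$. Thus $\theta=O(\log\log r/\log r)$.

(a) Each level set $A$ of $\pi_{k(N-1)}$ contains a site of $Q'\times\{0\}$, so $\|\psi1_A\|^2\ge r^{d+1}$. The projection of $e$ onto $H_{N-1}$ therefore has squared norm
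$$\sum_A\frac{\langle e,\psi1_A\rangle^2}{\|\psi1_A\|^2}\le\frac{\langle e,\psi\rangle^2}{r^{d+1}}=O(\|e\|^2/r).$$
Since $\lambda_0/r\to0$, this proves (a).

(b) Since $c\psi\in H_0$, the mean contributes
$$\frac{\|c\psi\|^2}{2\sigma^2\lambda_0}=O((\log r)^{\beta-2})$$
to the relative entropy. The remaining contribution is at most the symmetrized relative entropy of the two centred laws, which equals
$$\frac12\sum_{n\ne n'}\Big(\frac{\lambda_n}{\lambda_{n'}}+\frac{\lambda_{n'}}{\lambda_n}-2\Big)\|E_nsE_{n'}\|_{\rm HS}^2.\tag{3}$$

The elements $s^{\pm1}$ take functions of $\pi_{kn}$ to functions of $\pi_{k(n+1)}$. By the third property of weights, they take unit vectors of $H_n$ to within $O(N^{-10})$ of $H_{n+1}$. Hence $\|E_nsE_{n'}\|_{\rm HS}^2=O(N^{-17})$ when $|n-n'|\ge2$. These terms contribute $O(\lambda_0N^{-15})=o(1)$ to (3).

The terms with $|n-n'|=1$ contribute
$$O\Big(\theta^2\sum_{n<N}\frac{\operatorname{rank}E_n}{(n+1)^2}\Big)=O\big(\theta^2(\log r)^{1+\beta}\big)=o(1),$$
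by summation by parts and because $\beta<1$. ∎

On $Q\times\mathbf Z^d$ put
$$\psi_0=K_0e^{-|u|/r},\qquad\psi_{ij}=\psi_0+(\partial_im_0^j)(u/r),$$
where the constant $K_0$ is so large that $\psi_{ij}\ge\psi_0/2$. With the prescribed values on $Q'\times\mathbf Z^d$, these are weights. Writing $c=c_{s^{-1}}$, Taylor's formula gives, on all of $Y$,
$$(sm-m)^j=\rho^j-\Big(\sum_ic^i\Big)\psi_0+\sum_ic^i\psi_{ij},\qquad\|\rho^j\|_2^2=O(|Q|r^{d-2})=o(\sigma^2).\tag{4}$$

Independently for each coordinate $j$, set
$$\varphi^j=m^j+\sigma\Big(\xi+\xi_0+\sum_i\xi_{ij}\Big),$$
where the summands are independent centred Gaussian fields with covariances $I$, $C_{\psi_0}$ and $C_{\psi_{ij}}$. This law is equivalent to an i.i.d. Gaussian law. Lemma 2.2(a) gives the variance condition.

To compare $s\varphi$ with $\varphi$, assign each term of (4) to the corresponding Gaussian summand. Relative entropy is additive for independent fields and does not increase when they are summed. So (4) and Lemma 2.2(b) give $\mathrm{KL}(s\gamma\,\|\,\gamma)\to0$. This proves (2), and Theorem A. ∎

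### 2.4 Proof of Corollary 1

(a) An infinite injective path in $\mathbf Z$ with steps at most $k$ passes within distance $k$ of every point of some half-line. The limit set of a half-orbit contains a minimal set, so it meets $Z_0$. Hence $Z=B_kZ_0$ is a $k$-barrier. Moreover
$$p_Z(n)\le(2n+2k+1)\,\#\pi_{2n+k}(Z_0)=o(n^2/\log n).$$

(b) Every clopen partition of a subshift is determined by finitely many coordinates, so case 2 applies. In a linearly repetitive subshift all $n$-patterns occur in one ball of radius $O(n)$, so the complexity is $O(n^2)$.

(c) The Penrose group consists of the homeomorphisms of the space of rhombus Penrose tilings with a marked vertex that move the mark by a local rule. Replace the five edge vectors by nearby rational vectors and clear denominators. This deforms the tilings, in a uniformly bi-Lipschitz way, into parallelogram tilings with vertices in $\mathbf Z^2$.

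The integer translates of the deformed tilings form a $\mathbf Z^2$-subshift. It is linearly repetitive because Penrose tilings are. The marked tilings form a clopen subset, and extension by the identity embeds the Penrose group in the full group. Now apply (b). ∎

## 3. Proof of Theorem B

Let $E\subseteq\mathbf T$ be a finite union of arcs. For most $x$ in a very large box, $E$ looks the same just to the left and just to the right of $\bar x$. We will show that some correlation between the two sides can always be passed to a smaller box, with summable losses. In a fixed box, almost invariance under interval exchanges rules out such a correlation.

Fix $2<b'<b<a<\min(3,1/\omega)$, and put $\delta_n=n^{-b}$.

### 3.1 The Diophantine input

**Lemma 3.1.** *There is $\kappa>0$ such that the following hold for large $n$.*

- *(a) For all $z\in\mathbf R^d$ and $t\in\mathbf T$ there is $x\in\mathbf Z^d$ with $|x-z|\le2n^{b/a}$ and $\operatorname{dist}(\bar x,t)\le\delta_n$.*
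- *(b) For every arc $I$ of length $20\delta_n$, the proportion of $x\in B_n$ with $\bar x\in I$ is $O(n^{-\kappa})$.*

*Proof.* Put $r=n^{b/a}$ and $\delta=\delta_n=r^{-a}$.

(a) This is a standard transference argument. Take smooth probability densities $\chi$ and $\phi$ supported in $[-1,1]^d$ and $[-1,1]$. View $\phi_\delta=\delta^{-1}\phi(\cdot/\delta)$ as a function on $\mathbf T$. Poisson summation gives
$$r^{-d}\sum_x\chi(x/r)\phi_\delta(\bar x-t)=\sum_{q\in\mathbf Z}\hat\phi(q\delta)e^{-2\pi iqt}\sum_{p\in\mathbf Z^d}\hat\chi(r(p-q\alpha)).$$
Choose $a'\in(a,1/\omega)$. If $0<|q|\le r^{a'}$, then $r\|q\alpha\|\ge cr^{1-a'\omega}$. If $|q|>r^{a'}$, then $|q|\delta>r^{a'-a}$. By the rapid decay of $\hat\chi$ and $\hat\phi$, the sum is $1+o(1)$, uniformly in $t$. So some $x\in B_r$ has $\operatorname{dist}(\bar x,t)\le\delta$. Translating by a lattice point nearest to $z$ proves (a).

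(b) Choose $y\in B_{2r}$ with $\bar y\in[21\delta,23\delta]$. Put $\kappa=(1-b/a)/2$. The translates of $\{x:\bar x\in I\}$ by $sy$, for $0\le s<n^\kappa$, are disjoint. Their densities in $B_n$ differ by $O(n^\kappa r/n)=O(n^{-\kappa})$. This proves (b). ∎

### 3.2 Rules and scores

Let $\Omega$ be the set of finite unions of arcs $[t,t')\subseteq\mathbf T$. A *rule* is a function $F:\Omega\to[0,1]$. It has *window* $I$ if $F(E)$ depends only on $E\cap I$. For $x\in\mathbf Z^d$, the rule $\tau_xF(E)=F(E-\bar x)$ then has window $I+\bar x$.

We usually suppress $E$ from the notation. Put
$$\langle F\rangle_n=\frac1{|B_n|}\sum_{x\in B_n}\tau_xF(E).$$
Then
$$|\langle\tau_yF\rangle_n-\langle F\rangle_n|\le d|y|/n.\tag{5}$$

An *$n$-pair* is a pair of rules $(f,h)$ with respective windows $(-\delta_n,0)$ and $(0,\delta_n)$. Writing $u=\langle fh\rangle_n$ and $v=\langle(f+h)/2\rangle_n$, define
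$$Q_n(f,h)=u-v^2,\qquad S_n(f,h)=u-v^2-v^3.$$
We call $S_n$ the *score*. Note that
$$S_n\le Q_n\le\langle fh\rangle_n-\langle f\rangle_n\langle h\rangle_n.\tag{6}$$

Since $b'>2$, we can fix an integer $k\ge2$ such that $L=200k^2$ satisfies $12L\le k^{b'}$. Put $\eta=(2L)^{-3}$. Direct substitution shows that
$$Q_n(f,h)\ge1/L\ \Longrightarrow\ S_n\Big(\frac f{2L},\frac h{2L}\Big)\ge\eta.\tag{7}$$

### 3.3 Passing to a smaller box

**Proposition 3.2.** *There is a constant $C$ with the following property. Let $m<n$ be integers and $R=n/m$. Assume that $R$ is sufficiently large and $\log R/\log n$ is sufficiently small. Then each $n$-pair $(f,h)$ has a list of at most $R^C$ $m$-pairs, independent of $E$, such that for every $E\in\Omega$ some pair $(f',h')$ in the list satisfies*
$$S_m(f',h')\ge\min\{S_n(f,h),\eta\}-C(\log R)^{-1/4}.$$

*Proof.* We construct $(f',h')$ for a given $E$, and count the possible outcomes at the end. Write $\langle\cdot\rangle=\langle\cdot\rangle_m$, $\delta=\delta_n$ and $\varepsilon=(\log R)^{-1/4}$. Note that $\delta_m=R^b\delta$. Probabilities and medians of a rule $F$ refer to $\tau_xF(E)$ with $x$ uniform in $B_m$.

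By (7), we are done if we find any $m$-pair with $Q_m\ge1/L$.

If $S_n(f,h)\le0$, take the zero pair. If $S_n(f,h)>0$ and $v>1/5$, then $Q_n>1/125$, and we replace $(f,h)$ by the rescaled pair in (7). We may therefore assume that $v\le1/5$.

**Step 1: shifts and offsets.** By Lemma 3.1(a), fix $y$ with $|y|\le2n^{b/a}$ and $\bar y\in[4\delta,6\delta]$. Since $\log R/\log n$ is small, we have $2n^{b/a}\le m/R^4$. By (5), shifts by $sy$ with $|s|\le R^b$ change averages by $O(1/R)$.

For each point $z$ of the grid $(m/R)\mathbf Z^d\cap[-n,n]^d$, fix $w\in\mathbf Z^d$ with $|w-z|\le m/R$ and $\bar w\in[-\delta,\delta]$. Take $w=0$ for $z=0$. Let $W$ be the set of these offsets. It has $O(R^{2d})$ elements. Every point of $B_n$, and every point of the convex hull of $W$, is within $3m/R$ of $W$. Neither $y$ nor $W$ depends on $E$.

Let $\xi=(\xi^1,\xi^2)=(fh,(f+h)/2)$. By (5), the vector $(u,v)=\langle\xi\rangle_n$ is within $O(1/R)$ of the average of $\langle\tau_z\xi\rangle$ over $z\in B_n$. Round each $z$ to $W$ and apply Carathéodory's theorem in $\mathbf R^2$. This gives $w_1,w_2,w_3\in W$ and convex weights $p_1,p_2,p_3$ with
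$$(u,v)=\sum_{i=1}^3p_i\langle\tau_{w_i}\xi\rangle+O(1/R).\tag{8}$$
Put $w_0=0$. The eight rules $\xi_{ie}=\tau_{w_i}\xi^e$, for $0\le i\le3$ and $e=1,2$, have window $(-2\delta,2\delta)$.

**Step 2: a scale at which left and right agree.** Let
$$A_\ell^\pm=\frac1\ell\sum_{s=1}^\ell\tau_{\pm sy}.$$
For $|s|\le2\ell$, the operator $(\tau_{sy}-1)A_\ell^+$ on $\ell^2(\mathbf Z^d)$ has Fourier multiplier $O(\min\{\ell|\vartheta|,1/(\ell|\vartheta|)\})$, where $e^{i\vartheta}$, $|\vartheta|\le\pi$, is the multiplier of $\tau_y$. The squares of these bounds have bounded sum over the powers of two $\ell$.

Apply Plancherel's theorem to the functions $x\mapsto\tau_x\xi_{ie}(E)$, cut off outside $B_{2m}$. We get
$$\sum_\ell\sum_{i,e}\max_{|s|\le2\ell}\big\langle|(\tau_{sy}-1)A_\ell^+\xi_{ie}|^2\big\rangle=O(1),$$
where $\ell$ runs over the powers of two up to $R^{(b-b')/2}$. Their number is comparable to $\log R=\varepsilon^{-4}$. So for one such $\ell$, the rules $P_{ie}^\pm=A_\ell^\pm\xi_{ie}$ satisfy
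$$\langle|\tau_{sy}P_{ie}^+-P_{ie}^+|\rangle=O(\varepsilon^2)\qquad(|s|\le2\ell,\ \text{all }i,e).\tag{9}$$
The case $s=-(\ell+1)$ gives $\langle|P_{ie}^--P_{ie}^+|\rangle=O(\varepsilon^2)$. The rules $P_{ie}^-$ and $P_{ie}^+$ have windows $(-8\ell\delta,0)$ and $(0,8\ell\delta)$.

**Step 3: concentration.** Let $c_{ie}$ be a median of $P_{ie}^+$, rounded down to $\varepsilon\mathbf Z$.

Suppose that $P_{ie}^+>c_{ie}+2\varepsilon$ with probability at least $1/200$. Let $\phi$ be $0$ below $c_{ie}+\varepsilon$, be $1$ above $c_{ie}+2\varepsilon$, and be linear in between. Then $\phi(P_{ie}^+)$ vanishes with probability at least $1/2$, so its variance is at least $1/400$. By (9), the $m$-pair $(\phi(P_{ie}^-),\phi(P_{ie}^+))$ has
$$Q_m\ge1/400-O(\varepsilon)\ge1/L,$$
and we are done. The lower tail is treated in the same way. We may thus assume that
$$\mathbf P(|P_{ie}^+-c_{ie}|>2\varepsilon)\le1/100\quad\text{for all }i,e.\tag{10}$$

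**Step 4: the case in which $|c_{ie}-c_{0e}|\le5\varepsilon$ for all $i,e$.** Put $D^\pm=\max_{i,e}|P_{ie}^\pm-c_{ie}|$. For $\theta\in\varepsilon^2\mathbf Z\cap[2\varepsilon,3\varepsilon]$, let $\chi^\pm=1_{\{D^\pm\le\theta\}}$ and $\chi=\chi^+$.

The proportion of these thresholds that separate two given numbers $t,t'$ is $O(|t-t'|/\varepsilon+\varepsilon)$. By (9), we can therefore choose $\theta$ so that
$$\langle|\chi^--\chi|\rangle+\frac1\ell\sum_{s=1}^\ell\langle|\tau_{-sy}\chi-\chi|\rangle=O(\varepsilon).$$
It follows that
$$\langle\chi\xi_{ie}\rangle=\langle\chi P_{ie}^+\rangle+O(\varepsilon)=c_{ie}\langle\chi\rangle+O(\varepsilon).$$
By the assumption of this step, $\langle\chi\xi\rangle=\langle\chi\,\tau_{w_i}\xi\rangle+O(\varepsilon)$ for each $i$.

Define the $m$-pair
$$f'=\chi^-f+1-\chi^-,\qquad h'=\chi^+h+1-\chi^+.$$
Its averages $u'=\langle f'h'\rangle$ and $v'=\langle(f'+h')/2\rangle$ equal $\langle\chi\xi^e+1-\chi\rangle+O(\varepsilon)$ for $e=1$ and $e=2$ respectively. Using (8), we obtain
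$$(u',v')=(u+\Delta_1,v+\Delta_2)+O(\varepsilon),\qquad\Delta_e=\sum_{i=1}^3p_i\langle(1-\chi)(1-\xi_{ie})\rangle.$$

Since $fh\le(f+h)/2$, we have $\Delta_1\ge\Delta_2\ge0$. By (10), $\Delta_2\le0.08$, so $v+\Delta_2\le0.28$. On $[0,0.28]$ the derivative of $t^2+t^3$ is less than $1$. Hence $S_m(f',h')\ge S_n(f,h)-O(\varepsilon)$, as required.

**Step 5: the case in which $|c_{ie}-c_{0e}|>5\varepsilon$ for some $i,e$.** We use repeated subdivision to find a pair with $Q_m\ge1/L$.

Let $J$ be the least integer with $k^J\ge10dR$, and put $\ell_j=8\ell(12L)^j$. Our choice of $k$ gives
$$\ell_J\le8R^{(b-b')/2}(10dkR)^{b'}\le R^b.\tag{11}$$
For $0\le j\le J$ we try to construct a rule $T_j$ with window $(-\ell_j\delta,\ell_j\delta)$, and offsets $z_j,z_j'\in W$, such that
$$|\langle\tau_{z_j}T_j\rangle-\langle\tau_{z_j'}T_j\rangle|\ge\frac45,\qquad|z_j-z_j'|\le\frac{2n}{k^j}+\frac{12m}R.\tag{12}$$

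For $j=0$, let $T_0$ be the indicator of $A_\ell^+\xi^e\ge(c_{ie}+c_{0e})/2$, and take the offsets $0$ and $w_i$. Then (12) follows from (10).

Suppose $T_j$ has been constructed, with $j<J$. Put $y_j=\ell_jy$. For $w\in W$ and $1\le s<L$, consider
$$(\tau_{w-sy_j}T_j,\ \tau_{w+sy_j}T_j).\tag{13}$$
This is an $m$-pair, by (11) and because $\bar y_j\in[4\ell_j\delta,6\ell_j\delta]$. If one of these pairs has $Q_m\ge1/L$, we are done.

Otherwise put
$$U=\frac1L\sum_{s=0}^{L-1}\tau_{2sy_j}T_j.$$
This rule has window $(-\ell_{j+1}\delta,\ell_{j+1}\delta)$. For every $w\in W$ we have
$$\big\langle(\tau_wU-\langle\tau_wT_j\rangle)^2\big\rangle\le\frac1{4L}+\frac1L+O(1/R)\le\frac2L.\tag{14}$$
Indeed, expand the square. Up to $O(1/R)$, each diagonal term is at most $1/4$, and each off-diagonal term is the value of $Q_m$ on a pair (13).

Divide the segment $[z_j,z_j']$ into $k$ equal parts, and round the interior division points to $W$. Two consecutive points $z_{j+1},z_{j+1}'$ give means $\langle\tau_zT_j\rangle$ differing by at least $4/(5k)$. Their distance is at most $|z_j-z_j'|/k+6m/R$, which gives the distance bound in (12).

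Choose $\theta_j\in\frac1{10k}\mathbf Z$ between these two means, at distance at least $1/(3k)$ from both. Put $T_{j+1}=1_{\{U\ge\theta_j\}}$. By (14) and Chebyshev's inequality, at each of the two offsets the translate of $U$ falls on the wrong side of $\theta_j$ with probability at most $18k^2/L<1/10$. So (12) holds for $j+1$.

The construction cannot reach $j=J$. There $|z_J-z_J'|<m/(2d)$, so (12) would contradict (5). Hence some pair (13) has $Q_m\ge1/L$.

**Counting.** Each possible output is specified by the following data:

- boundedly many choices from sets of bounded size;
- at most three offsets in $W$;
- the integer $\ell$;
- boundedly many numbers in $[0,1]$ from grids of mesh $\varepsilon$ or $\varepsilon^2$;
- a sequence of at most $J=O(\log R)$ thresholds $\theta_j$, each with at most $10k+1$ possible values.

The weights $p_i$ enter only the analysis. So there are $R^{O(1)}$ possible outputs, and they form the required list. ∎

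### 3.4 The contradiction

Put $n_j=2^{j^{10}}$, so that $j^9\le\log_2(n_j/n_{j-1})\le10j^9$. By Proposition 3.2 there is $C_1$ such that, for large $j$, every $n_j$-pair has an ordered list of at most $2^{C_1j^9}$ *children*. These are $n_{j-1}$-pairs, and for every $E$ one of them has score at least $\min\{S_{n_j},\eta\}-j^{-2}$.

Fix an integer $T\ge2C_1+2$. Let $i$ be large, and put $n=n_i$ and $K=i^{10}$. Below, $o(1)$ refers to $i\to\infty$.

Choose $\lambda\in\Lambda\cap[\delta_n,3\delta_n]$. For $x,x'\in B_n$ with $\operatorname{dist}(\bar x,\bar x')>10\delta_n$, the *swap* of $x$ and $x'$ exchanges the arcs $[\bar x,\bar x+\lambda)$ and $[\bar x',\bar x'+\lambda)$ by translations. Let $\Sigma\subseteq\mathrm{IET}(\alpha)$ be the finite set of products of at most $K$ swaps with disjoint supports.

For $g\in\Sigma$, $m\ge n$ and every $m$-pair,
$$|S_m(gE)-S_m(E)|=O(Km^{-\kappa}+n/m).\tag{15}$$
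To see this, note that $g$ permutes $\mathbf Z^d\cong\Lambda$ and moves each point by at most $2n$. For a rule $F$ with window $(-\delta_m,\delta_m)$, we have $\tau_{gx}F(gE)=\tau_xF(E)$ unless $\bar x$ is within $\delta_m$ of one of the at most $4K$ breakpoints of $g$. Now apply Lemma 3.1(b).

Suppose that $\mathrm{IET}(\alpha)$ is amenable. Then the orbit of $[0,1/2)$ in $\Omega$ carries a finitely supported probability measure $\mu$ with
$$\|g\mu-\mu\|_1\le1/n\qquad(g\in\Sigma).\tag{16}$$

**A starting pair.** For an integer $j_*$, consider the $n_{j_*}$-pair
$$f(E)=1_E(-\delta_{n_{j_*}}/2),\qquad h(E)=1_E(\delta_{n_{j_*}}/2).$$
For each $E\in\operatorname{supp}\mu$, equidistribution shows that its score tends to $\frac12-\frac14-\frac18=\frac18$ as $j_*\to\infty$. Choose $j_*>i+T$ so large that the score is at least $\eta$ throughout $\operatorname{supp}\mu$. Call this pair $\Pi_{j_*}$.

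**A stable descent.** Put $\eta_j=\eta-2\sum_{l>j}l^{-2}$. Let $\zeta_j$ be independent random variables, uniform on $[0,j^{-2}]$. For $E\in\Omega$ and $j=j_*,\dots,i+T+1$, let $\Pi_{j-1}(E)$ be the first child of $\Pi_j(E)$ whose score at $E$ is at least $\eta_{j-1}+\zeta_j$. If there is none, take the first child. Write $\Pi(E)=\Pi_{i+T}(E)$.

For $E\in\operatorname{supp}\mu$, induction shows that a suitable child always exists, so $\Pi_j(E)$ has score at least $\eta_j$.

The descents for $E$ and $gE$ can first differ at step $j$ only if the random threshold falls between the two scores of some child. For $j>i+T$ we have
$$n_{j-1}/n\ge2^{T(j-T)^9}\ge2^{(C_1+1)j^9}.$$
So (15) gives, uniformly in $E\in\Omega$, $g\in\Sigma$ and $j_*$,
$$\mathbf P(\Pi(gE)\ne\Pi(E))=O\Big(\sum_{j>i}j^22^{C_1j^9}\big(j^{10}n_{j-1}^{-\kappa}+2^{-(C_1+1)j^9}\big)\Big)=o(1).\tag{17}$$

For the last $T$ generations we make no choice. Let $\mathcal D(\Pi)$ be the set of all $T$-th generation descendants of $\Pi$. It consists of $2^{O(i^9)}$ $n$-pairs. For $E\in\operatorname{supp}\mu$, some member of $\mathcal D(\Pi(E))$ has score at least $\eta_i\ge\eta/2$.

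**Random swaps.** Independently sample $E$ from $\mu$ and $x_1,x_1',\dots,x_K,x_K'$ uniformly from $B_n$. For an $n$-pair put
$$Z_{f,h}(E)=\frac1K\sum_{l=1}^K\tau_{x_l}f(E)\big(\tau_{x_l}h(E)-\tau_{x_l'}h(E)\big).$$
Let $\mathcal A(E)$ be the event that $Z_{f,h}(E)\ge\eta/4$ for some $(f,h)\in\mathcal D(\Pi(E))$. By (6), the mean of $Z_{f,h}(E)$ over the sample points is at least the score. Chebyshev's inequality therefore gives
$$\mathbf P(\mathcal A(E))=1-o(1).\tag{18}$$

By Lemma 3.1(b), with probability $1-O(K^2n^{-\kappa})=1-o(1)$ the images of the $2K$ sample points in $\mathbf T$ are pairwise more than $10\delta_n$ apart. In that case, let $g$ be the product of a uniformly random subset of the $K$ swaps of $x_l$ and $x_l'$. Otherwise let $g=1$.

The $l$-th swap exchanges the right windows at $\bar x_l$ and $\bar x_l'$. It fixes all the other right windows and all the left windows. So it reverses the sign of the $l$-th summand of $Z_{f,h}$ and preserves the others.

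Condition on $E$, on the $\zeta_j$, and on a separated sample. For each fixed pair, $Z_{f,h}(gE)$ is then an average of $K$ numbers in $[-1,1]$ with independent random signs. By Hoeffding's inequality it reaches $\eta/4$ with probability at most $e^{-\eta^2K/32}$. A union bound over $\mathcal D(\Pi(E))$, together with (17), gives
$$\mathbf P(\mathcal A(gE))\le o(1)+2^{O(i^9)}e^{-\eta^2i^{10}/32}=o(1).\tag{19}$$

However, $E$ is independent of all the other random choices. By (16), the probabilities in (18) and (19) differ by at most $1/n$. This contradiction proves Theorem B. ∎

## 4. Proofs of Theorem C and Corollary 2

An action on a set is *extensively amenable* if there is an invariant mean on its finite subsets that gives full weight to the sets containing any given point. We use four known facts.

- **(F1)** An action is extensively amenable if and only if every finitely generated subgroup acts extensively amenably on each of its orbits [JMMS, Lemma 2.2].
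- **(F2)** A transitive action of a finitely generated group with recurrent Schreier graph is extensively amenable [JNS], [JMMS, §4].
- **(F3)** A subgroup of IET that acts extensively amenably on $\mathbf T$ is amenable [JMMS, §5].
- **(F4)** A group acting on a set with an invariant mean and amenable stabilizers is amenable [JM, Lemma 3.2].

### Proof of Theorem C

Let $G=\mathrm{IET}(\alpha)$, and write $gt=t+\overline{c_g(t)}$ with $c_g(t)\in\mathbf Z^3$. Each non-zero linear form $\ell$ on $\mathbf R^3$ defines an action of $G$ on bounded functions $F:\mathbf T\to\mathbf R$ by
$$(gF)(gt)=F(t)+\ell(c_g(t)).$$
Let $\mathcal F$ be the disjoint union of these $G$-sets.

*The stabilizers are amenable.* If $gF=F$, then $|\ell(c_g(t))|\le2\|F\|_\infty$. So each orbit in $\mathbf T$ of a finitely generated subgroup of the stabilizer admits an injective Lipschitz map into the slab $\{u\in\mathbf Z^3:|\ell(u)|\le2\|F\|_\infty\}$. The orbit therefore has at most quadratic growth, and is recurrent by the Nash-Williams criterion. By (F1)–(F3), the stabilizer is amenable.

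By (F4), it remains to find almost invariant probability measures on $\mathcal F$.

Fix a finite set $S\subseteq G$. Choose $k$ such that its translations and breakpoints come from $B_k$. Take $q\to\infty$ and $p\in\mathbf Z^3$ such that $\theta=q\alpha-p$ satisfies $q|\theta|^2\to0$. Put $\ell(u)=u\cdot\theta$ and $r=\lfloor1/(50|\theta|)\rfloor$. Then $r\ge k$ eventually, $q/r^2\to0$, and
$$\bar u=\frac{p\cdot u+\ell(u)}q,\qquad|\ell(u)|<\frac18\quad(u\in B_{2r}).$$

The arcs $I_j=[(j+\frac14)/q,(j+\frac34)/q]$, for $j\in\mathbf Z/q$, thus contain no breakpoint of any $s\in S$. Fix $s$, and let $c_j$ be the value of $c_s$ on $I_j$. The map $\pi(j)=j+p\cdot c_j$ is a permutation of $\mathbf Z/q$, because $sI_j$ contains the midpoint of $I_{\pi(j)}$.

For $\mathbf u=(u_j)\in(B_{2r})^{\mathbf Z/q}$, define a sawtooth function by
$$F_{\mathbf u}\Big(\frac{j+z}q\Big)=z\qquad\text{for }-\tfrac12+\ell(u_{j-1})\le z<\tfrac12+\ell(u_j).$$
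If all $u_j\in B_r$, then
$$sF_{\mathbf u}=F_{\mathbf u'},\qquad u'_{\pi(j)}=u_j+c_j.\tag{20}$$
Indeed, $s$ sends $t=(j+z)/q$ to $(j+p\cdot c+z+\ell(c))/q$, where $c=c_s(t)$. If $|z|\le1/4$, then $|z+\ell(c)|<3/8$, which is within the range of every tooth. If $z>1/4$, then $c=c_j$, and $t$ moves together with the right endpoint of its tooth. If $z<-1/4$, then $c=c_{j-1}$, and $t$ moves together with the left endpoint.

Choose the $u_j$ independently, with law proportional to $\max(r-|u|,0)^2$. The Hellinger affinity between this law and its translate by a vector of $B_k$ is $1-O(r^{-2})$. So the affinity between the laws of $\mathbf u$ and $\mathbf u'$ is $1-O(q/r^2)\to1$. By (20), the laws of $F_{\mathbf u}$ are almost invariant under $S$. ∎

### Proof of Corollary 2

(a) Apply Theorem B to $\alpha=(2^{1/4},2^{1/2},2^{3/4})$.

(b) Choose $\alpha\in\mathbf R^d$ satisfying the hypothesis of Theorem B. On each coset of $\Lambda$ in $\mathbf T$, the group $\mathrm{IET}(\alpha)$ acts through $W(\mathbf Z^d)$. If $W(\mathbf Z^d)$ acted extensively amenably, then (F1) and (F3) would make $\mathrm{IET}(\alpha)$ amenable.

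(c) The condition in Theorem C defines a dense $G_\delta$ set. For $w>1/3$, let $\mathcal W_w$ be the set of $\alpha\in\mathbf R^3$ with $\|q\alpha\|<q^{-w}$ for infinitely many $q$. Jarník's theorem [Ja] gives $\dim_H\mathcal W_w=4/(1+w)$.

The rationally dependent vectors form a set of dimension $2$. Apart from them, Theorems B and C show that the amenable parameters contain $\mathcal W_w$ for every $w>1/2$, and are contained in $\mathcal W_w$ for every $w<1/2$. Their dimension is therefore $8/3$. ∎
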